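\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\T}{{\mathbb T}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\al}{{\alpha}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\card}{\mathop{\rm card}}
\newcommand{\SL}{{\rm SL}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{thma}{The growth gap theorem}

\theoremstyle{remark}
\newtheorem*{que1}{Question {\rm 1}}
\newtheorem*{que2}{Question {\rm 2}}
\newtheorem*{rem}{Remark}

\numberwithin{equation}{section}

\title[A growth gap for quasi-periodic cocycles]
{A growth gap for analytic quasi-periodic cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Growth sequences, quasi-periodic cocycles, Lyapunov exponents,
almost Mathieu operator.\newline
$2020$ {\it Mathematics Subject Classification} 37C55, 37H15, 47B36.}

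\begin{document}
\begin{abstract}
We prove a Denjoy--Koksma inequality for products of analytic matrices along
a rotation, without assuming a positive or simple Lyapunov exponent. For rotation
numbers of bounded type it gives a gap between polynomial and exponential
growth for projective skew products of the two-torus, H\"older continuity of
the Lyapunov exponents and of the density of states at all energies, and
positive Hausdorff dimension of the spectrum of the critical almost Mathieu
operator. We also prove joint continuity of the Lyapunov exponents for
matrices of any size and any number of frequencies.
\end{abstract}
\maketitle

\section{\sc Main results}

Let $f$ be a diffeomorphism of a compact Riemannian manifold. Its
{\it growth sequence} is
$$
\Gamma_n(f)=\max\bigl(\max_x\|Df^n(x)\|,\ \max_x\|Df^{-n}(x)\|\bigr),
\qquad n\ge1.
$$
The problem of finding which rates of growth occur in a given class of
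diffeomorphisms goes back to D'Ambra and Gromov \cite{DG}. For the interval,
Polterovich and Sodin discovered the following dichotomy.

\begin{thma}[\cite{PS}] The growth sequence of an increasing $C^2$
diffeomorphism of $[0,1]$ either grows exponentially or is $O(n^2)$.
\end{thma}

Borichev \cite{Bor} sharpened this theorem in the $C^\infty$ class and found a
weaker gap between the classes $C^1$ and $C^2$; for later work see
\cite{W,BM,DN}. The proofs of the gap in \cite{PS} and \cite{Bor} have two
steps. One shows that the logarithm of the maximal derivative is an almost
convex function of $n$, and then that a sublinear, almost convex sequence must
grow slowly.

Here we carry this scheme beyond dimension one, to linear and projective
dynamics driven by a rotation. We first introduce some notation.
Let $\T=\R/\Z$, let $\al\in\T^\nu$, and let $A$ be a continuous map from
$\T^\nu$ to the complex $d\times d$ matrices, not necessarily invertible.
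Put $A_0=I$,
\begin{gather*}
A_n(x)=A(x+(n-1)\al)\cdots A(x+\al)A(x),\\
\beta_n=\log\max_{x\in\T^\nu}\|A_n(x)\|,\qquad
L=L(\al,A)=\lim_{n\to\infty}\frac{\beta_n}n=\inf_{n\ge1}\frac{\beta_n}n .
\end{gather*}
We call $\al$ {\it irrational} if $1,\al_1,\dots,\al_\nu$ are rationally
independent. In this case, by unique ergodicity \cite{F}, $L$ is the top
Lyapunov exponent $\lim\frac1n\int\log\|A_n\|$ of the cocycle $(\al,A)$.

We use the maximum norm $|\cdot|$ on $\R^\nu$, and write $\|\theta\|$ for the
distance from $\theta\in\R^\nu$ to $\Z^\nu$. If $A$ extends holomorphically to
$|\im z|<h$ and continuously to the closure, then $\|A\|_h$ is its maximal
norm there. For $h,K>0$, let $\A_\al(d,h,K)$ consist of all such $A$ with
$$
\|A\|_h\le e^K,\qquad L(\al,A)\ge-K .
$$
The second condition is automatic if $\det A=1$.

For $\nu=1$ and irrational $\al\in(0,1)$, let $a_1,a_2,\dots$ be the partial
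quotients of $\al$, let $p_m/q_m$ be its convergents ($q_0=1$), and put
$$
S_m=a_1+\dots+a_m .
$$
The number $\al$ has {\it bounded density} if $S_m=O(m)$. This includes the
numbers of bounded type, and so all quadratic irrationals.

\begin{thm}\label{t1}
Let $\nu=1$, let $\al$ be irrational, and let $A\in\A_\al(d,h,K)$.

{\rm (A)} There is $C=C(d,h,K)$ such that
\begin{equation}\label{dk}
0\le\beta_n-nL\le C\Bigl(S_m+\frac n{q_m}\Bigr),\qquad n,m\ge1 .
\end{equation}

{\rm (B)} If $\al$ has bounded density, then there is $C=C(\al,d,h,K)$ such that
$$
\|A_n(x)\|\le(2n)^Ce^{nL},\qquad x\in\T,\quad n\ge1.
$$
\end{thm}

For $d=1$ and $A=e^\varphi$, inequality \eqref{dk} is the classical
consequence of the Denjoy--Koksma inequality for the Birkhoff sums of
$\varphi$. For almost every $\al$ and every $\e>0$ one has
$S_m=O(m\log^{1+\e}m)$ by a theorem of Khinchin, and then \eqref{dk} gives
$$
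\beta_n-nL=O\bigl(\log n\,(\log\log n)^{1+\e}\bigr).
$$

For Schr\"odinger cocycles with $L>0$ and strongly Diophantine $\al$, Goldstein
and Schlag \cite{GS1,GS2} bounded $\beta_n-nL$ by a power of $\log n$, with
constants depending on a positive lower bound for $L$. The $\SL_2(\R)$
cocycles that are subcritical in the sense of Avila \cite{Av1} are understood
through almost reducibility \cite{AJ,Av2}. These methods do not reach the
critical cocycles, for which $L=0$ and almost reducibility fails. To our
knowledge, no general polynomial bound was available there, even for the
golden mean. Such a bound is known for Sturmian potentials \cite{IRT}, also
under the bounded density condition, by means of the trace map.

The arithmetic condition in Theorem~\ref{t1}~(B) cannot be relaxed.

\begin{thm}\label{t2}
Let $d=\nu=1$ and $A(x)=1-e^{2\pi ix}$. For every irrational $\al$ we have
$L=0$ and
\begin{equation}\label{low}
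\max_{1\le n\le2q_m}\beta_n\ge\frac{S_m}{8\pi}-2m,\qquad m\ge1 .
\end{equation}
In particular, $\beta_n=O(\log n)$ only if $\al$ has bounded density.
\end{thm}

The products in this example are shifted Sudler products, and finer results of
the same kind can be found in \cite{AB}. We include a short proof.

Now we return to diffeomorphisms. A real-analytic map $A:\T\to\SL_2(\R)$
defines a real-analytic diffeomorphism of the two-torus $\T\times\R{\rm P}^1$,
$$
f(x,[v])=(x+\al,[A(x)v]).
$$

\begin{thm}\label{t3}
If $\al$ has bounded density, then for some $C=C(f)$,
$$
e^{2nL}\le\Gamma_n(f)\le C\,n^C e^{2nL},\qquad n\ge1.
$$
Thus $\Gamma_n(f)$ grows either exponentially or at most polynomially.
\end{thm}

For very well approximable $\al$ there is no such gap; see the remark in
Section~\ref{s3}.

\begin{que1} Let $\al$ not have bounded density. Is there always a
diffeomorphism $f$ of this form with $L=0$ and superpolynomial growth sequence?
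\end{que1}

Since the constant in \eqref{dk} is uniform in $A$, the inequality controls the
dependence of $L$ on $A$. This has consequences for the Schr\"odinger operators
$$
(H_xu)_n=u_{n+1}+u_{n-1}+V(x+n\al)u_n,\qquad u\in\ell^2(\Z),
$$
with real-analytic $V:\T\to\R$. Denote by $\Sigma$ their common spectrum, and by
$\mathcal N$ the density of states measure.

\begin{thm}\label{t4}
Let $\nu=1$, and let $\al$ be irrational.

{\rm (A)} Let $A,A'\in\A_\al(d,h,K)$ and $\e=\max_\T\|A-A'\|$. There is
$C=C(d,h,K)$ such that, for every $m\ge1$,
$$
\e\le e^{-CS_m}\quad\Longrightarrow\quad|L(\al,A)-L(\al,A')|\le C/q_m .
$$
If $\al$ has bounded density, then $|L(\al,A)-L(\al,A')|\le C'\e^\gamma$, where
$C'$ and $\gamma>0$ depend only on $\al,d,h,K$.

{\rm (B)} If $\al$ has bounded density, then for every real-analytic $V$ there
are $C,\gamma>0$ such that $\mathcal N(I)\le C|I|^\gamma$ for all intervals $I$.
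For every open interval $I$ meeting $\Sigma$, the Hausdorff dimension of
$\Sigma\cap I$ is at least $\gamma$.
\end{thm}

Applied to the exterior powers of $A$, part (A) gives the same estimates for all
Lyapunov exponents, as long as $\int\log|\det A|$ is bounded below. H\"older
continuity was known when $L>0$ \cite{GS1}, more generally in the presence of a
gap between the exponents (see \cite{DK}), and in the almost reducible regime
\cite{AJ}.

The main new example is the critical almost Mathieu operator,
$V(x)=2\cos2\pi x$, for which $L=0$ on $\Sigma$ \cite{BJ}. For every $\al$ of
bounded density, its transfer matrices grow at most polynomially, uniformly on
$\Sigma$, and $\Sigma$ has positive Hausdorff dimension. This dimension is always
at most $1/2$ \cite{JK}. Helffer, Liu, Qu and Zhou \cite{HLQZ} proved its
positivity for a dense set of $\al$ whose partial quotients are eventually
large, a set that does not contain the golden mean. A Diophantine condition
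alone would not suffice for the H\"older estimate in (B): it fails for this
operator at certain Diophantine $\al$, see \cite[Chapter~8]{B2} and the
introduction of \cite{AJ}.

We deduce Theorem~\ref{t1} from an inequality that holds for any number of
frequencies. Put
$$
\eta_k=\eta_k(\al)=\min\{\|t\al\|:t\in\Z,\ 2^k\le t<2^{k+1}\},\qquad k\ge0 .
$$

\begin{thm}\label{t5}
{\rm (A)} There is $C=C(d,h,K)$ such that for all $\al\in\T^\nu$ and
$A\in\A_\al(d,h,K)$,
\begin{equation}\label{gen}
\beta_n-nL\le C\sum_{k\ge0}\min(n,2^k)\,(2^{-k}+\eta_k),\qquad n\ge1 .
\end{equation}

{\rm (B)} Fix $d,\nu,h$. The function $L(\al,A)\in[-\infty,\infty)$ is jointly
continuous in $\al$ and in $A$, for the norm $\|\cdot\|_h$, at every pair with
irrational $\al$. Consequently, all Lyapunov exponents are jointly continuous on
the set of such pairs.
\end{thm}

For $\nu=1$, joint continuity is due to Bourgain and Jitomirskaya \cite{BJ} in
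the $\SL_2$ case, and to Avila, Jitomirskaya and Sadel \cite{AJS} in general.
For $\nu\ge2$ it is due to Bourgain \cite{B1} for Schr\"odinger cocycles, and to
Powell \cite{Po} for $d=2$. Duarte and Klein \cite{DK} treat all $d$ for a
fixed Diophantine $\al$. The case $\nu\ge2$, $d\ge3$ with no arithmetic
condition appears to be new.

\begin{que2} If $\nu\ge2$ and $\eta_k=O(2^{-k/\nu})$, then \eqref{gen} gives
$\beta_n-nL=O(n^{1-1/\nu})$. What is the best exponent?
\end{que2}

Finally, as on the interval \cite{Bor}, a weaker gap survives when we lower the
regularity. Denote by $\widehat A(j)$ the Fourier coefficients of $A$.

\begin{thm}\label{t6}
Let $\nu=1$, let $\al$ be of bounded type, and let $1<s<2$, $\rho>0$. If
$\|\widehat A(j)\|\le K\exp(-\rho|j|^{1/s})$ for all $j\in\Z$, and $L\ge-K$, then
$$
\beta_n-nL\le C(\al,d,s,\rho,K)\,n^{s-1},\qquad n\ge1 .
$$
\end{thm}

A uniform bound $\beta_n-nL=o(n)$ makes $L$ continuous, and continuity fails in
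the Gevrey classes with $s>2$ \cite{GWYZ}. So no uniform bound of this kind
holds for $s>2$.

The paper is organized as follows. In Section~\ref{s2} we prove an almost
convexity inequality for $\beta_n$ and a lemma on sequences, and derive
Theorems~\ref{t1} and \ref{t5}. This division into two steps is taken from
\cite{PS,Bor}. The inequality itself comes from the vanishing of a determinant
of Hankel type; the Cayley--Hamilton identity plays a related role in Bochi's
estimates of the joint spectral radius \cite{Boc}. We use neither large
deviation estimates nor the avalanche principle. Theorem~\ref{t2} is proved in
Section~\ref{s3}, Theorems~\ref{t3} and \ref{t4} in Section~\ref{s4}, and
Theorem~\ref{t6} in Section~\ref{s5}.

\section{\sc Proofs of Theorems~\ref{t1} and \ref{t5}}\label{s2}

{\bf 2.1.} For a real sequence $c=\{c_n\}_{n\ge0}$ and positive integers $n,t$
with $dt\le n$, put
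$$
\Delta_tc(n)=(d+1)c_n-\max_{\pi}\sum_{j=0}^dc_{n+(\pi(j)-j)t},
$$
where $\pi$ runs over the permutations of $\{0,\dots,d\}$ other than the
identity. All indices here lie in $[0,2n]$. For $d=1$ this is
$2c_n-c_{n-t}-c_{n+t}$. Since $\sum_j(\pi(j)-j)=0$, adding an affine sequence to
$c$ does not change $\Delta_tc$.

\begin{lem}\label{l1}
Let $dt\le n$ and $r=2d\|t\al\|$. Suppose that $A$ is holomorphic in a
neighborhood of the strip $|\im z|\le r$, that $\beta_0,\dots,\beta_{2n}$ are
finite, and that
\begin{equation}\label{hyp}
\log\|A_l(z)\|\le\beta_l+D,\qquad 0\le l\le2n,\quad|\im z|\le r .
\end{equation}
Then
$$
\Delta_t\beta(n)\le3(d+1)D+\log\,(d+1)!\,.
$$
\end{lem}

\begin{proof}
Choose $x\in\R^\nu$ and unit vectors $v,w\in\C^d$ such that the holomorphic
function $F(z)=w^*A_n(z)v$ satisfies $|F(x)|=e^{\beta_n}$.

First we find a point $z$ such that $F$ is large at all the points $z+jt\al$,
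$0\le j\le d$. Take $\theta\in\R^\nu$ with $\theta\equiv t\al\pmod{\Z^\nu}$ and
$|\theta|=\|t\al\|$. The function of one complex variable
$$
u(\zeta)=\beta_n+D-\log|F(x+\zeta\theta)|
$$
is superharmonic in a neighborhood of the strip $|\im\zeta|\le2d$. It is
non-negative in this strip by \eqref{hyp}, and $u(0)=D$. For $0\le j\le d$, the
disc of radius $2d$ centered at $j$ lies in the strip, and its Poisson kernel at
the point $0$ is at least $(2d-j)/(2d+j)\ge1/3$. Therefore,
$$
\frac1{2\pi}\int_0^{2\pi}u(j+2de^{i\varphi})\,d\varphi\le3u(0)=3D .
$$
Summing over $j$, we find $\zeta$ with $|\zeta|=2d$ and
$\sum_{j=0}^du(\zeta+j)\le3(d+1)D$. For $z=x+\zeta\theta$ we have
$|\im z|\le r$, and by periodicity
\begin{equation}\label{diag}
\sum_{j=0}^d\log|F(z+jt\al)|\ge(d+1)(\beta_n-2D).
\end{equation}

Next, consider the $(d+1)\times(d+1)$ matrix
$$
M_{jk}=w^*A_{n+(k-j)t}(z+jt\al)\,v,\qquad 0\le j,k\le d .
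$$
The product in $M_{jk}$ runs over the time interval from $jt$ to $n+kt$, and all
these intervals contain the time $n$. Cutting them at this time, we get
$$
M_{jk}=\bigl[w^*A_{kt}(z+n\al)\bigr]\,\bigl[A_{n-jt}(z+jt\al)v\bigr].
$$
The first factor is a row of length $d$ depending only on $k$, and the second is
a column depending only on $j$. Hence $M$ has rank at most $d$, and $\det M=0$.
Since $M_{jj}=F(z+jt\al)$, expanding the determinant and using \eqref{hyp} gives
\begin{multline*}
\prod_{j=0}^d|F(z+jt\al)|\le\sum_{\pi\ne{\rm id}}\prod_{j=0}^d|M_{j,\pi(j)}|\\
\le(d+1)!\,e^{(d+1)D}\max_{\pi\ne{\rm id}}
\exp\sum_{j=0}^d\beta_{n+(\pi(j)-j)t}.
\end{multline*}
Together with \eqref{diag}, this proves the lemma.
\end{proof}

{\bf 2.2.} The next statement takes the place of the lemmas on almost convex
sequences in \cite[Lemma~2.3]{PS} and \cite[Section~4]{Bor}. Put
$$
I_k=\Z\cap[2^{k+1}d,2^{k+2}d),\qquad k\ge0 .
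$$

\begin{lem}\label{l2}
Let $0\le b_n\le Bn$ for $n\ge0$, and let $b_n=o(n)$. Suppose that for every
$k\ge0$ there are an integer $t_k\in[2^k,2^{k+1})$ and a number $E_k\ge0$ such
that
$$
\Delta_{t_k}b(n)\le E_k,\qquad n\in I_k .
$$
Then
$$
b_n\le2dB+32d^2\sum_{k\ge0}\min(n,2^k)\,2^{-k}E_k,\qquad n\ge1 .
$$
\end{lem}

\begin{proof}
Let $\psi$ be the least concave sequence with $\psi\ge b$. Then
$0\le\psi_n\le Bn$ and $\psi_n=o(n)$, so the increments of $\psi$ decrease to
$0$. Put $\sigma_l=2\psi_l-\psi_{l-1}-\psi_{l+1}\ge0$, $l\ge1$. We have
\begin{equation}\label{rep}
\psi_n=\sum_{l\ge1}\sigma_l\min(n,l),\qquad
\sum_{l\ge1}\sigma_l=\psi_1\le B .
\end{equation}
If $\sigma_n>0$, then $\psi_n=b_n$; otherwise we could decrease $\psi_n$
slightly and still have a concave majorant.

Let $n\in I_k$, $\sigma_n>0$, and $t=t_k$. Since $\psi\ge b$ with equality at
$n$, we have $\Delta_t\psi(n)\le\Delta_tb(n)\le E_k$. Subtracting from $\psi$ a
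supporting affine function at $n$, we obtain a non-positive sequence
$\tilde\psi$ which vanishes at $n$ and is monotone on each side of $n$. Every
permutation other than the identity moves one index up and another one down.
Hence
$$
\sum_{j=0}^d\tilde\psi_{n+(\pi(j)-j)t}\le\tilde\psi_{n+t}+\tilde\psi_{n-t},
\qquad\pi\ne{\rm id},
$$
and therefore
$$
E_k\ge2\psi_n-\psi_{n-t}-\psi_{n+t}=\sum_{|j|<t}(t-|j|)\sigma_{n+j}
\ge2^{k-1}\sum_{n\le l\le n+t/2}\sigma_l .
$$
Going from left to right, we cover the set $\{l\in I_k:\sigma_l>0\}$ by at most
$4d$ intervals $[n,n+t/2]$ whose left endpoints belong to this set. Thus,
$$
\sum_{l\in I_k}\sigma_l\le8d\,2^{-k}E_k .
$$
Now we use \eqref{rep}. The terms with $l<2d$ contribute at most $2dB$, and
$\min(n,l)\le4d\min(n,2^k)$ for $l\in I_k$. The assertion follows.
\end{proof}

\begin{proof}[{\bf 2.3.} Proof of Theorem~{\rm\ref{t5}~(A)}]
Put $b_n=\beta_n-nL$. Then $0\le b_n\le2Kn$, $b_n=o(n)$, and
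$\Delta_tb=\Delta_t\beta$.

Let $z=x+iy$ with $0<|y|\le h$. The three lines theorem, applied to
$\zeta\mapsto A_l(x+\zeta y/|y|)$ in the strip $0\le\im\zeta\le h$, gives
\begin{equation}\label{three}
\log\|A_l(z)\|\le\beta_l+\frac{|y|}h\bigl(l\log\|A\|_h-\beta_l\bigr)
\le\beta_l+\frac{2Kl}h|y| .
\end{equation}
Let $dt\le n$. If $2d\|t\al\|<h$, then \eqref{hyp} holds with
$D=8dKn\|t\al\|/h$, and Lemma~\ref{l1} applies. If $2d\|t\al\|\ge h$, then
$b_n\le2Kn\le4dKn\|t\al\|/h$, while $\Delta_tb(n)\le(d+1)b_n$. In both cases we
arrive at the almost convexity inequality
\begin{equation}\label{ac}
\Delta_tb(n)\le C_0\,(1+n\|t\al\|),\qquad C_0=C_0(d,h,K).
\end{equation}
Choose $t_k\in[2^k,2^{k+1})$ with $\|t_k\al\|=\eta_k$. By \eqref{ac},
Lemma~\ref{l2} applies with $B=2K$ and $E_k=4dC_0(1+2^k\eta_k)$. This gives
\eqref{gen}, since the sum in \eqref{gen} is at least $1$.
\end{proof}

\begin{proof}[{\bf 2.4.} Proof of Theorem~\rm\ref{t1}]
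We use the standard facts
\begin{equation}\label{cf}
\|q_l\al\|<\frac1{q_{l+1}},\qquad q_{l+2}\ge2q_l,\qquad
2^{(m-1)/2}\le q_m\le\prod_{l=1}^m(1+a_l)\le2^{S_m}.
\end{equation}

(A) Let $J_l$ be the set of $k\ge0$ such that $q_l\le2^k<q_{l+1}$. If $k\in J_l$,
then $[2^k,2^{k+1})$ contains a multiple of $q_l$, and so
\begin{equation}\label{eta}
\eta_k\le\frac{2^{k+1}}{q_lq_{l+1}},\qquad k\in J_l .
\end{equation}
Hence,
$$
\sum_{k\in J_l}\eta_k\le\frac4{q_l},\qquad
\sum_{k\in J_l}2^k\eta_k\le\frac{4q_{l+1}}{q_l}\le8a_{l+1}.
$$
Using the second estimate for $l<m$ and the first one for $l\ge m$, we get
$$
\sum_{k\ge0}\min(n,2^k)\eta_k\le8S_m+4n\sum_{l\ge m}\frac1{q_l}
\le8S_m+\frac{16n}{q_m}.
$$
Separating the terms with $2^k<q_m$, we also get
$$
\sum_{k\ge0}\min(n,2^k)2^{-k}\le1+\log_2q_m+\frac{2n}{q_m}
\le2S_m+\frac{2n}{q_m}.
$$
Now \eqref{dk} follows from \eqref{gen}.

(B) Take the least $m\ge1$ with $2^{(m-1)/2}\ge n$. Then $q_m\ge n$ and
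$m\le2\log_2(2n)$, so the right-hand side of \eqref{dk} is $O(\log2n)$.
\end{proof}

{\bf 2.5.} For the continuity statement we need to know that the tails of the
series $\sum\eta_k$ are small, with no arithmetic condition on $\al$.

\begin{lem}\label{l3}
For every $\al\in\T^\nu$ and $0<\e\le1/2$,
$$
\card\{k\ge0:\eta_k>\e\}\le1+3\nu\log_2(1/\e).
$$
\end{lem}

\begin{proof}
Let $P$ be a finite set of integers $k\ge1$ with $\eta_k>\e$, all in one residue
class modulo $3$. Put $s_k=3\cdot2^{k-1}$, and consider the sums of $s_k$ over the
subsets of $P$. Take two distinct subsets, and let $k$ be the largest element of
their symmetric difference. The absolute value of the difference of the two sums
is within $s_k/7<2^{k-1}$ of $s_k$, so it lies in $(2^k,2^{k+1})$. Multiplying
all the sums by $\al$, we therefore obtain $2^{\card P}$ points of $\T^\nu$ at
mutual distances greater than $\e$. Comparing volumes, we get
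$2^{\card P}\le\e^{-\nu}$. It remains to add up the three residue classes and
the index $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{t5}~(B)}]
Denote by $r_m(\al)$ the maximal distance from a point of $\T^\nu$ to the set
$\{t\al:0\le t<2^m\}$. The function $r_m$ is continuous, and $r_m(\al)\to0$ as
$m\to\infty$ if $\al$ is irrational. Translating this set by $2^k\al$, we see that
$\eta_k(\al)\le r_m(\al)$ for $k\ge m$. By Lemma~\ref{l3},
$$
\sum_{k\ge m}\eta_k(\al)\le\Omega(r_m(\al)),\qquad
\Omega(r)=\int_0^r\bigl(1+3\nu\log_2(1/\e)\bigr)\,d\e .
$$

Fix a pair $(\al,A)$ with irrational $\al$, and $K>0$ with $\|A\|_h<e^K$. For $A'$
close to $A$ and any $\al'$, the block diagonal cocycle $A'\oplus e^{-K}$ belongs
to $\A_{\al'}(d+1,h,K)$. Its numbers $\beta_n/n$ are
$$
\ell_n(\al',A')=\max\Bigl(\frac1n\log\max_x\|A'_n(x)\|,\,-K\Bigr),
$$
and they tend to $\ell(\al',A')=\max(L(\al',A'),-K)$. By \eqref{gen},
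$$
0\le\ell_n(\al',A')-\ell(\al',A')\le
C\Bigl(\frac{2^{m+1}}n+2^{1-m}+\Omega(r_m(\al'))\Bigr),
$$
where $C=C(d+1,h,K)$. Choosing first $m$ and then $n$, we make the right-hand
side arbitrarily small for all $\al'$ in a neighborhood of $\al$. Since $\ell_n$
is continuous, $\ell$ is continuous at $(\al,A)$. As $K$ can be arbitrarily
large, so is $L$.

For irrational $\al$, the Lyapunov exponents $L_1\ge\dots\ge L_d$ satisfy
$L_1+\dots+L_j=L(\al,\wedge^jA)$. This gives the continuity of $L_j$ where this
sum is finite. Where it equals $-\infty$, we use $jL_j\le L_1+\dots+L_j$.
\end{proof}

\section{\sc Proof of Theorem~\ref{t2}}\label{s3}

We test the function $U_n=\log|A_n|$ against a Riesz product, as in Hal\'asz's
method in discrepancy theory. Since $\int\log|A|=0$, we have $L=0$ and
$\widehat U_n(0)=0$. For $k\ne0$,
\begin{equation}\label{four}
|\widehat U_n(k)|=\frac1{2|k|}\cdot
\frac{|1-e^{2\pi ink\al}|}{|1-e^{2\pi ik\al}|}\le\frac1{4|k|\,\|k\al\|}.
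\end{equation}
Recall that the numbers $\theta_l=|q_l\al-p_l|$ decrease, and that
$$
\frac1{2q_{l+1}}<\theta_l<\frac1{q_{l+1}},\qquad
\theta_{l-1}=a_{l+1}\theta_l+\theta_{l+1}.
$$

Let $l_1<\dots<l_r$ be all the indices $0\le l<m$ with $a_{l+1}\ge10$. If there
are none, then \eqref{low} follows from $\beta_n\ge0$. Put $Q_j=q_{l_j}$ and
$\Theta_j=\theta_{l_j}$. Then $\Theta_j=\|Q_j\al\|<1/10$, and
\begin{equation}\label{lac}
Q_{j+1}\ge10Q_j,\qquad\Theta_{j+1}\le\Theta_j/10,\qquad Q_{j+1}\Theta_j>1/2 .
\end{equation}
For a given $n$, choose phases $\omega_j$ so that
$\int U_n(x)\cos(2\pi Q_jx+\omega_j)\,dx=|\widehat U_n(Q_j)|$, and put
$$
R(x)=\prod_{j=1}^r\bigl(1+\cos(2\pi Q_jx+\omega_j)\bigr).
$$
We have $R\ge0$ and $\int R=1$, so $\beta_n\ge\int U_nR$.

Expand $R$ into exponentials with frequencies $k=\sum\epsilon_jQ_j$,
$\epsilon_j\in\{0,\pm1\}$. Consider the terms whose first and last non-zero
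$\epsilon$'s have indices $j<j'$. The absolute values of their coefficients add up
to $2^{j'-j-1}$. For these terms, \eqref{lac} gives $|k|\ge\frac89Q_{j'}$,
$\|k\al\|\ge\frac89\Theta_j$, and $Q_{j'}\Theta_j>\frac12\,10^{j'-j-1}$. By
\eqref{four}, $|\widehat U_n(k)|\le10^{-(j'-j-1)}$. Summing over all pairs $j<j'$,
we obtain
$$
\beta_n\ge\sum_{j=1}^r|\widehat U_n(Q_j)|-\frac54\,m .
$$
Furthermore,
$$
|\widehat U_n(Q_j)|\ge\frac{1-\cos2\pi n\Theta_j}{4\pi Q_j\Theta_j}
\ge\frac{a_{l_j+1}}{4\pi}\,(1-\cos2\pi n\Theta_j).
$$
For $N=2q_m$ we have $N\Theta_j>1$, and hence
$\bigl|\sum_{n=1}^N\cos2\pi n\Theta_j\bigr|\le1/(2\Theta_j)<N/2$. Averaging over
$1\le n\le N$, we conclude that
$$
\max_{1\le n\le N}\beta_n\ge\frac1{8\pi}\sum_{j=1}^ra_{l_j+1}-\frac54\,m
\ge\frac{S_m-9m}{8\pi}-\frac54\,m\ge\frac{S_m}{8\pi}-2m .
$$

Finally, suppose that $\beta_n=O(\log n)$. Then $S_m=O(m+\log q_m)$. By
\eqref{cf} and the concavity of the logarithm, $\log q_m\le m\log(1+S_m/m)$. Thus
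$S_m/m=O(1+\log(1+S_m/m))$, and so $S_m/m$ is bounded. \qed

\begin{rem}
Theorem~\ref{t3} also needs some arithmetic condition. Suppose that
$\log q_{l+1}\ge e^{q_l}$ for infinitely many $l$, and let
$$
\varphi(x)=\sum_{l\ge1}e^{-q_l}\cos2\pi q_lx,\qquad
A={\rm diag}(e^{\varphi},e^{-\varphi}).
$$
Then $L=0$. For $n=\lfloor q_{l+1}/2\rfloor$, the Fourier coefficient of
$\sum_{j<n}\varphi(x+j\al)$ at the frequency $q_l$ has modulus at least
$ne^{-q_l}/\pi$. By \eqref{comp} below, $\log\Gamma_n(f)=o(n)$, but
$\log\Gamma_n(f)\ge cn/\log n$ for infinitely many $n$.
\end{rem}

\section{\sc Proofs of Theorems~\ref{t3} and \ref{t4}}\label{s4}

\begin{proof}[{\bf 4.1.} Proof of Theorem~\rm\ref{t3}]
The map $A$ belongs to $\A_\al(2,h,K)$ for some $h,K$. We use the angular metric
on $\R{\rm P}^1$. At a point $(x,[v])$ with $\|v\|=1$, the differential of $f^n$ is
triangular. Its diagonal entries are $1$ and $\|A_n(x)v\|^{-2}$, and the maximum of
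the latter over $v$ is $\|A_n(x)\|^2$. The remaining entry has modulus at most
$$
\frac{\|\partial_xA_n(x)\|}{\|A_n(x)v\|}\le\|\partial_xA_n(x)\|\,\|A_n(x)\|.
$$
By \eqref{three} and the Cauchy estimate on a disc of radius $h/n$,
$\|\partial_xA_n(x)\|\le(n/h)e^{2K+\beta_n}$. The same estimates hold for $f^{-n}$,
because inversion in $\SL_2$ is the restriction of a linear isometry of the space
of matrices. Therefore, for every $\al$,
\begin{equation}\label{comp}
e^{2\beta_n}\le\Gamma_n(f)\le Cn\,e^{2\beta_n}.
\end{equation}
It remains to apply Theorem~\ref{t1}~(B).
\end{proof}

\begin{proof}[{\bf 4.2.} Proof of Theorem~\rm\ref{t4}]
(A) Let $C_1$ be the constant in \eqref{dk}, and put $M=e^{C_1S_m}$,
$\lambda=L(\al,A)+C_1/q_m$. Then $\|A_n(x)\|\le Me^{\lambda n}$ for all $x\in\T$
and $n\ge0$. Write $A'=A+(A'-A)$ and expand the product $A'_n$. A term with $j$
factors $A'-A$ has norm at most $M^{j+1}e^{\lambda(n-j)}\e^j$. Hence,
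$\|A'_n(x)\|\le M(e^\lambda+M\e)^n$, and
$$
L(\al,A')\le\lambda+M\e e^{-\lambda}\le L(\al,A)+\frac{C_1}{q_m}+e^KM\e .
$$
If $\e\le e^{-(C_1+1)S_m}$, then $M\e\le e^{-S_m}\le1/q_m$ by \eqref{cf}.
Exchanging $A$ and $A'$, we get the first assertion with $C=C_1+e^K$.

Suppose now that $S_m\le Rm$ for all $m$. For $0<\e\le e^{-CR}$, take the largest
$m$ with $\e\le e^{-CRm}$. By \eqref{cf}, $1/q_m\le2\e^\gamma$ with
$\gamma=(\log2)/(2CR)$. For larger $\e$ it suffices to note that both exponents lie
in $[-K,K]$.

(B) This is the usual deduction from the Thouless formula. Let $L(E)$ be the
exponent of the cocycle
$$
A^E(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix},\qquad E\in\C .
$$
The formula states that $L(E)=\int\log|E-E'|\,d\mathcal N(E')$ for all $E\in\C$,
and the support of $\mathcal N$ is $\Sigma$ (see \cite{AS,CS}). Since $\det A^E=1$,
the cocycles $A^E$ with ${\rm dist}(E,\Sigma)\le1$ lie in one class
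$\A_\al(2,h,K)$. For $E\in\Sigma$ and $0<\e\le1$, part (A) gives
\begin{multline*}
\frac{\log2}2\,\mathcal N([E-\e,E+\e])
\le\frac12\int\log\Bigl(1+\frac{\e^2}{(E-E')^2}\Bigr)\,d\mathcal N(E')\\
=L(E+i\e)-L(E)\le C'\e^\gamma .
\end{multline*}
Thus $\mathcal N(I)\le C|I|^\gamma$ for all intervals $I$. It follows that every
Borel set of positive $\mathcal N$-measure has Hausdorff dimension at least
$\gamma$. This applies to $\Sigma\cap I$ whenever $I$ is open and meets $\Sigma$.
\end{proof}

\section{\sc Proof of Theorem~\ref{t6}}\label{s5}

In this section constants depend only on $\al,d,s,\rho,K$. Replacing $A$ by
$e^{-L}A$ and $K$ by $Ke^K$, we may assume that $L=0$, so that $\beta_l\ge0$ for all
$l$. Put
$$
M=K\sum_{j\in\Z}\exp\bigl(-\tfrac\rho2|j|^{1/s}\bigr)\ge\max_\T\|A\|\ge1 .
$$
Fix $n\ge1$. Let $P$ be the partial sum of the Fourier series of $A$ over
$|j|\le(Rn)^s$, where $R$ is a large constant. Then
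$$
\max_\T\|A-P\|\le Me^{-\rho Rn/2},\qquad
\|P\|_h\le M\quad\text{for }h=\frac\rho{4\pi}(Rn)^{1-s}.
$$
If $R$ is large enough, independently of $n$, then for $0\le l\le2n$,
$$
\max_\T\|A_l-P_l\|\le2nM^{2n}e^{-\rho Rn/2}\le\frac12 .
$$
Hence the numbers $\beta_l^P=\log\max_\T\|P_l\|$ satisfy
$|\beta^P_l-\beta_l|\le\log2$ for $l\le2n$. The three lines theorem gives
$$
\log\|P_l(z)\|\le\beta_l^P+\frac{|\im z|}h\,(2n\log M+\log2),
\qquad l\le2n,\quad|\im z|\le h .
$$

Let $dt\le n$. If $2d\|t\al\|<h$, we apply Lemma~\ref{l1} to $P$ with
$D=Cn^s\|t\al\|$. Otherwise, $\beta_n\le n\log M\le Cn^s\|t\al\|$. In both cases,
$$
\Delta_t\beta(n)\le C\,(1+n^s\|t\al\|).
$$
Since $\al$ is of bounded type, \eqref{eta} gives $\eta_k\le C2^{-k}$. So
Lemma~\ref{l2} applies to $\beta$ with $B=\log M$ and $E_k=C2^{k(s-1)}$. As
$1<s<2$, we obtain
$$
\beta_n\le C+C\sum_{k\ge0}\min(n,2^k)\,2^{k(s-2)}\le Cn^{s-1}.
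$$
This completes the proof. \qed

\end{document}
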